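\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\def\D{\mathcal D}\def\G{\mathcal G}\def\K{\mathcal K}\def\Q{\mathcal Q}
\def\cS{\mathcal S}\def\R{\mathcal R}\def\I{\mathcal I}\def\rr{\mathbb R}
\def\g{\mathfrak g}\def\p{\mathfrak p}\def\fa{\mathfrak a}\def\n{\mathfrak n}
\def\h{\mathfrak h}\def\f{\mathfrak f}
\def\al{\alpha}\def\be{\beta}\def\om{\omega}\def\la{\lambda}\def\si{\sigma}
\def\Aut{\mathrm{Aut}}\def\Ad{\mathrm{Ad}}\def\ad{\mathrm{ad}}

\begin{document}

\title[Symmetries of generic 2-distributions on closed manifolds]{Generic Rank 2 Distributions on Closed 5-Manifolds -- The Lichnerowicz Conjecture for Connected Symmetry Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth generic $2$-distribution on a closed $5$-manifold is flat as soon as the identity component of its automorphism group is noncompact. This settles the Lichnerowicz conjecture for connected groups for this parabolic geometry of real rank two, with no assumption of analyticity or homogeneity. It follows that a closed conformal manifold of signature $(2,3)$ with holonomy $G_2$ has no essential conformal Killing field.
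\end{abstract}

\keywords{generic distributions; parabolic geometries; Lichnerowicz conjecture; conformal Killing fields; conformal holonomy}
\maketitle

\section{Introduction and statement of results}

We begin with the problem and the two theorems of this paper. Manifolds and distributions are of class $C^\infty$.

\subsection{Generic rank 2 distributions}

A rank $2$ distribution $\D$ on a $5$-manifold $M$ is \emph{generic} if $[\D,\D]$ has rank $3$ and $[\D,[\D,\D]]=TM$. Cartan \cite{Cartan} attached to $\D$ a geometry modelled on $G_2/P\cong S^2\times S^3$ and a quartic $W\in\Gamma(S^4\D^*)$. The quartic vanishes exactly when $\D$ is \emph{flat}, i.e., locally isomorphic to the model. The automorphisms of $\D$ form a Lie group, whose identity component we denote by $\Aut_0(\D)$.

Nurowski \cite{Nur} found that $\D$ determines a conformal class $[g]_\D$ of signature $(2,3)$. Hammerl and Sagerschnig \cite{HS} showed that, for oriented $M$, these are the classes with conformal holonomy contained in $G_2$. They also split the conformal Killing fields into symmetries of $\D$ and almost Einstein scales:
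\begin{equation}\label{HS}
\mathbf{cKf}([g]_\D)=\mathbf{sym}(\D)\oplus\mathbf{aEs}([g]_\D).
\end{equation}
This leaves the question of how such fields can act on a closed manifold.

\subsection{The Lichnerowicz conjecture}

Ferrand \cite{Fer} and Obata \cite{Oba} proved Lichnerowicz's conjecture that the round sphere is the only closed Riemannian manifold with noncompact conformal group. Frances \cite{Fr07} extended this to parabolic geometries of real rank one. He then conjectured \cite{Fr08} that a closed parabolic geometry is flat whenever its automorphism group is \emph{essential}, which here means that it preserves no scale; see \cite{Alt}.

In real rank at least three this is false. There are counterexamples with essential flows in conformal geometry \cite{Fr15} and for many other types \cite{Eri,Ald}. Real rank two is the borderline, and it contains the Lorentzian conjecture of D'Ambra and Gromov \cite{DG}. The published results there that we know of assume analyticity \cite{MP,FM23}, homogeneity \cite{Meh} or a large group \cite{Pec}, or they concern the neighbourhood of a fixed point \cite{CM}. Generic $2$-distributions have real rank two, and we prove:

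\begin{thma}
Let $\D$ be a generic rank $2$ distribution on a closed connected $5$-manifold. If $\Aut_0(\D)$ is not compact, then $\D$ is flat.
\end{thma}

\subsection{Conformal Killing fields}

The counterexamples in \cite{Fr15} include signature $(2,3)$. Combined with \eqref{HS}, Theorem~A shows that none has holonomy $G_2$.

\begin{thmb}
Let $\D$ be a generic rank $2$ distribution on a closed connected oriented $5$-manifold $M$.
\begin{enumerate}
\item If $\D$ is not flat, then $\Aut_0(\D)$ preserves a metric in $[g]_\D$. If moreover there is no almost Einstein scale, for instance if the conformal holonomy is $G_2$, then the identity component of the conformal group is compact.
\item If $M$ is simply connected and $\Aut_0(\D)$ is not compact, then $(M,\D)$ is isomorphic to $G_2/P$.
\end{enumerate}
\end{thmb}

We do not treat disconnected groups, nor the conformal Killing fields with a nonzero almost Einstein part.

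The main difficulty of the smooth case is that an orbit in $\{W\ne0\}$ may accumulate at points where $W$ vanishes to infinite order, so that limits carry no curvature. Section~\ref{s3} shows that a noncompact flow forces $W$ to have a multiple root, and it controls the degenerating frames uniformly up to the zero set of $W$. Sections~\ref{s4} and~\ref{s5} treat the two possible positions of the symmetry relative to this root.

The use of holonomy sequences and of short developments is due to Frances \cite{Fr07,Fr12}. The idea of simplifying such a sequence by moving its base point is from Frances and Melnick \cite{FM19}. The passage from recurrence to local isotropy follows Gromov and Zimmer; see \cite{DG}.

\section{Preliminaries on the Cartan geometry}\label{s2}

This section fixes notation. General references are \cite{CS,HS}. We assume that $M$ is closed, connected and oriented.

\subsection{Weights}

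Let $G$ be the split group $G_2\subset SO(3,4)$, acting on $(\rr^7,\langle\,,\rangle)$. It is transitive on the space $\Q$ of null rays. The stabilizer of a ray $o=[e]$ is $P=G_0\ltimes P_+$, with $G_0=GL_+(2,\rr)$. Let $\fa$ be the diagonal Cartan subalgebra of $\g_0$ and $A=\exp\fa$. We use coordinates $(\al,\be)$ on $\fa$ and on $A$, and write $(i,j)$ for the weight $i\al+j\be$. The roots are
\[
\pm(1,0),\quad\pm(0,1),\quad\pm(1,1),\quad\pm(2,1),\quad\pm(1,2),\quad\pm(1,-1).
\]
The coroots of the first five take the values $2m-n$, $2n-m$, $m+n$, $m$, $n$ on $(m,n)$. The root vectors $X_{ij}$ with $i+j>0$ span $\g_-$, and those with $i+j<0$ span $\p_+$. We put $E=X_{1,-1}$.

The weights of $\rr^7$ are $0$ and the short roots, and $e$ has weight $(-1,-1)$. Define $\si:P\to\rr$ by $p^{-1}e=\exp(\si(p))e$, so that $\si=\al+\be$ on $A$. We also put $\nu=\al+2\be$. Fix a Euclidean norm on $\rr^7$ for which a weight basis is orthonormal and a maximal compact subgroup of $G$ is orthogonal. We identify $\Q$ with the set of null vectors of norm one. The sign $\doteq$ means equality up to a nonzero constant factor.

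Let $(\pi:\G\to M,\om)$ be the regular normal Cartan geometry of $\D$. Points of $\G$ are called frames. We identify $X\in\g$ with the vector field $\om^{-1}(X)$ and write $\exp(u,\tau X)$ for its flow. Superscripts denote components, as in $\om^{ij}$ and $\om^\fa$. A function $F$ on $\G$ has \emph{weight} $(m,n)$ if $F(ua)=\exp(m\al+n\be)F(u)$ for $a\in A$. Then $X_{ij}F$ has weight $(m+i,n+j)$.

The \emph{lift} from $u$ of a path $g_\tau$ in $G$ with $g_0=1$ is the curve $u_\tau$ starting at $u$ with $\om(\dot u)=g^{-1}\dot g$. Equivariance of $\om$ gives the following rule. If $g_\tau p_\tau=p_0h_\tau$ with $p_\tau\in P$, then $u_\tau$ lifts $g_\tau$ if and only if $u_\tau p_\tau$ lifts $h_\tau$. All sufficiently short paths lift from all frames in a given compact set, and the lifts stay in a compact set.

\subsection{Curvature}

The curvature form $\Omega=\kappa(\om,\om)$ takes values in $\p$ \cite{HS}. Its harmonic part is $W$. The component $W_{mn}=W(X_{10}^m,X_{01}^n)$, with $m+n=4$, has weight $(m,n)$ and is killed by $\p_+$. A \emph{jet} is a weight vector in the span of the iterated derivatives of the $W_{mn}$ along $\g_-$.

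\begin{lemma}\label{jets}
The span of the jets is stable under $\g$ and contains all components of $\kappa$. The weight $(m,n)$ of a nonzero jet satisfies $m,n\ge0$ and $m+n\ge4$. If $m+n=4$, the jet is a constant multiple of $W_{mn}$.
\end{lemma}

\begin{proof}
The claims on weights are immediate. Elements of $\p$ bracket with the fields $X\in\g$ as they do in $\g$, which gives stability. Since $\kappa$ has values in $\p$, the Bianchi identity expresses $\partial\kappa$ linearly through first derivatives of $\kappa$ along $\g_-$. Now $\partial^*\kappa=0$, and the Kostant Laplacian is invertible on $\mathrm{im}\,\partial^*$. The claim on $\kappa$ follows by induction on the homogeneity.
\end{proof}

\begin{lemma}\label{schwarz}
Where $W_{04}\ne0$, put $\rho=|W_{04}|^{-1/8}$ and $R=\rho^3X_{01}^2\rho$. Then $R(u)$ depends only on the line in $\D$ spanned by $X_{01}$ at $u$. If $R$ is constant along $\exp(u,\tau X_{01})$ for $0\le\tau<\tau_0<\infty$, then $W_{04}$ does not tend to zero as $\tau\to\tau_0$.
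\end{lemma}

\begin{proof}
The function $R$ has weight zero. The $X_{ij}$ with $i<0$ kill $\rho$ and span an $\ad X_{01}$-stable space, so they kill $R$. The vector $X_{0,-1}$ kills $\rho$, and it kills $X_{01}^2\rho$ because $\rho$ has coroot weight $-1$. Finally, $(\rho^2)'''=2\rho^{-2}R'$ along the curve, so $\rho^2$ is a polynomial.
\end{proof}

\subsection{Symmetries}

Let $\xi\ne0$ be a symmetry, with flow $\phi^t$. We use the same letters for their lifts to $\G$. The function $s=\om(\xi)$ satisfies \cite{Cap}
\begin{equation}\label{kill}
ds=[s,\om]-\kappa(s,\om).
\end{equation}
Hence $s$ has no zeros. The component $s^{ij}$ has weight $(-i,-j)$.

The pair $(s^{21},s^{12})$ represents the class $\bar\xi$ of $\xi$ in $TM/[\D,\D]\cong\D\otimes\Lambda^2\D$, where $X_{21},X_{12}$ correspond to $X_{10},X_{01}$. By \eqref{kill}, the other components of $s$ are recursively linear combinations of derivatives of these two. Thus
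\begin{equation}\label{order}
\text{the order of vanishing of $\bar\xi$ is bounded on $M$.}
\end{equation}

\emph{In Sections \ref{s3}--\ref{s5} we assume that $U=\{W\ne0\}$ is nonempty and that the flow is not relatively compact.} We shall derive a contradiction. Automorphisms are isometries of a Riemannian metric on $\G$, so they act properly on $\G$. A one-parameter subgroup that is not relatively compact is properly embedded. Therefore
\begin{equation}\label{proper}
\text{the flow $\phi^t$ acts properly, and hence freely, on $\G$.}
\end{equation}
A family of frames is \emph{tame} if its members can be moved by the flow into one compact set. Jets and $s$ are flow-invariant, so they are bounded on tame families.

\section{Degenerating frames}\label{s3}

We first bring the degeneration of the flow into diagonal form. Then we use poles of the curvature to make this form uniform on $U$.

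\subsection{Straightening}

\begin{lemma}\label{straight}
Given $\eta>0$ and $c\in\rr$, there is a compact set $C\subset P$ with the following property. For every $p\in P$ with $\si(p)\ge c$ there are paths $g_\tau,h_\tau$ in $G$, $0\le\tau\le1$, starting at $1$ and of length at most $\eta$, such that $p_\tau=g_\tau^{-1}ph_\tau\in P$ and
\[
p_1\in C\,\{a\in A:\si(a)\ge0\}\,C.
\]
\end{lemma}

\begin{proof}
All implicit constants are independent of $p$.

1. Identify $\Q$ with the graph of $p^{-1}$ in $\Q\times\Q\subset\rr^{14}$, and give it the induced metric. Put $\si_p(z)=\log(|p^{-1}z|/|z|)$. For small $\delta>0$, let $\Gamma_p$ be the component of $(o,o)$ in the intersection of the graph with the open $\delta$-ball about $(o,o)$. These sets form a semialgebraic family, by Hardt's theorem \cite{BCR}. Any two points of $\Gamma_p$ are joined in it by a path of length $O(\delta)$ \cite[Chapter 4]{YC}.

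Let $\mu(p)$ be the infimum of $|d\si_p|$ over the points of $\Gamma_p$ where $\si_p\ge\si(p)$. Following the gradient line of $\si_p$ from $o$ shows that $\delta\mu(p)\le2\log\max(\|p\|,\|p^{-1}\|)$. But $\mu$ is semialgebraic, and a semialgebraic function of logarithmic growth is bounded. So a path $z_\tau$ of length $O(\delta)$ leads from $o$ to a point $z$ with $\si_p(z)\ge c$ and $|d\si_p(z)|=O(1)$.

Apply a local section of $G\to\Q$ through $1$ to $z_\tau$ and to $p^{-1}z_\tau$. This gives $g_\tau$ and $h_\tau$, and $\si(p_1)=\si_p(z)+O(1)$.

2. Write $p^{-1}=k_1ak_2$ with $k_1,k_2$ in the maximal compact subgroup and $a\in A$. Put $w=k_2z$. Then $|w|=1$, and $r=|aw|$ is bounded below. Let $e_i$, $|i|\le3$, be the weight basis, with $ae_i=a_ie_i$ and $a_{-i}=a_i^{-1}$. We claim that, for a fixed $\epsilon>0$, some index satisfies
\begin{equation}\label{dom}
|w_i|\ge\epsilon,\qquad a_i|w_i|\ge\epsilon r.
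\end{equation}
Suppose not. Let $S=\{i:|w_i|<\epsilon\}$ and $v=\sum_Sw_ie_i$. Then $|v|=O(\epsilon)$ and $|av-aw|=O(\epsilon r)$. Since $w$ is null,
\[
2\langle v,w\rangle=\langle v,v\rangle-\langle w-v,w-v\rangle .
\]
So there is an index $i$, with $i$ and $-i$ both in $S$ or both outside $S$, such that $\langle v,w\rangle=O(|w_iw_{-i}|)$. We make $v$ orthogonal to $w$ by adding $be_i$, where $|bw_{-i}|\doteq|\langle v,w\rangle|=O(\epsilon)$ and $b=O(|w_i|)$. If $\pm i\in S$, choose the sign of $i$ so that $a_i|w_i|\le|w_iw_{-i}|^{1/2}<\epsilon$. Otherwise choose it so that $|w_i|\le|w_{-i}|$. In both cases $b=O(\sqrt\epsilon)$ and $a_ib=O(\epsilon r)$.

The corrected $v$ is tangent to the null cone. It has length $O(\sqrt\epsilon)$ in the metric of the graph, while $d\si_p(v)=1+O(\sqrt\epsilon)$. For small $\epsilon$ this contradicts step 1.

If \eqref{dom} holds for $i=0$, nullity gives $j\ne0$ with $w_0^2=O(|w_jw_{-j}|)$. Then \eqref{dom} holds for $j$ with a smaller $\epsilon$. So we may take $i\ne0$.

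3. Choose $k$ in the maximal compact subgroup, normalizing $A$, with $ke=\mathrm{sign}(w_i)e_i$. Put $a'=k^{-1}ak$. The cell $\exp(\g_-)o$ consists of the rays with positive $e$-coordinate. By \eqref{dom} we have $[k^{-1}w]=\exp(X)o$, where both $X$ and $\Ad(a')X$ are bounded. Hence $k_2g_1=k\exp(X)c_1$ with $c_1\in P$ bounded, and
\[
p_1^{-1}=\big(h_1^{-1}k_1k\exp(\Ad(a')X)\big)\,a'c_1 .
\]
The bracket is bounded and lies in $P$. Since $\si(p_1)$ is bounded below, the lemma follows.
\end{proof}

\subsection{Limit frames}

We call $u$ a \emph{limit frame} if there are $u_k\to u$ and $a_k=(\al_k,\be_k)\in A$ such that the $u_ka_k$ are tame, $\al_k\to\infty$, and $\al_k+\be_k$ is bounded below. If $F$ is continuous, flow-invariant and of weight $(m,n)$, then
\begin{equation}\label{van}
F(u)\ne0\quad\Longrightarrow\quad m\al_k+n\be_k\ \text{is bounded above}.
\end{equation}

\begin{lemma}\label{dense}
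The limit frames project onto a dense subset of $M$.
\end{lemma}

\begin{proof}
Fix a compact $\K\subset\G$ that projects onto $M$, and a small open set in $M$. The integral of the Jacobian of $\phi^k$ over this set is at most the volume of $M$. So there are points $y_k$ in it at which these Jacobians are bounded. Choose $u_k\in\K$ over $y_k$, and $p_k\in P$ with $\phi^k(u_kp_k)\in\K$. The Jacobian at $y_k$ is comparable to $\exp(-5\si(p_k))$, so $\si(p_k)$ is bounded below.

Lift the paths of Lemma~\ref{straight}. After moving $y_k$ by $O(\eta)$, we obtain frames $u_k$ in a compact set and $a_k\in A$ with $\si(a_k)\ge0$, such that $\phi^k(u_ka_k)$ stays in a compact set. A rotation in $G_0$ arranges $\al_k\ge\be_k$. By \eqref{proper}, $\al_k\to\infty$. Now pass to a subsequence.
\end{proof}

For $l=1,2$ put $\deg_l(m,n)=lm-n$. Let $\n_l$ be spanned by the root vectors of positive $\deg_l$. Let $Q_l$ be generated by $\pm A\subset G_0$ and by the root groups in $P$ with $\deg_l\ge0$. Thus
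\[
Q_2=\pm A\exp\langle E,X_{0,-1},X_{-1,-2}\rangle,\qquad Q_1=Q_2\exp(\rr X_{-1,-1}).
\]
Let $\cS_1$ be the set of frames $u$ such that all jets of positive $\deg_1$ vanish along every curve that starts at $u$ and has velocity in $\n_1$. Let $\cS_2\subset\cS_1$ be the subset where the same holds for $\deg_2$ and $\n_2$. The set $\cS_l$ is closed, and it is invariant under $Q_l$ and under the flow.

\begin{lemma}\label{inS}
Every limit frame lies in $\cS_1$. If $\al_k+2\be_k$ is bounded below, it lies in $\cS_2$.
\end{lemma}

\begin{proof}
Under the respective hypothesis, $m\al_k+n\be_k\to\infty$ whenever $n\ge0$ and $\deg_l(m,n)>0$. By \eqref{van}, the jets of positive degree vanish at $u$. Also $\Ad(a_k^{-1})\to0$ on $\n_l\cap\g_-$. So curves from $u$ with velocity in $\n_l\cap\g_-$ consist of limit frames with the same $a_k$. A curve with velocity in $\n_l$ is the product of such a curve with a path in $\exp(\n_l\cap\p)\subset Q_l$.
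\end{proof}

\subsection{Poles}

Fix a compact $\K\subset\G$ and a root vector $X=X_\gamma\in\g_-$, and put $Z=X_{-\gamma}$. We call the ray $\exp(u,\pm\tau X)$, $\tau\ge0$, \emph{short} if there is a frame $up\in\K$ for which the curve $p^{-1}\exp(\pm\tau X)o$ is so short that it lifts from all of $\K$.

In a suitable normalization, $\exp(-cZ)\exp(\tau X)o=\exp\big(\tau(1-c\tau)^{-1}X\big)o$. Hence, if $u\exp(cZ)\in\K$ and $|c|$ is large, one of the two rays at $u$ is short.

\begin{lemma}\label{pole}
A short ray is defined for all $\tau\ge0$. If a jet $J$ is killed by $Z$ and the coroot of $\gamma$ takes the value $h$ on its weight, then $J=O(\tau^{-h})$ along the ray.
\end{lemma}

\begin{proof}
In the $SL_2$ of $\gamma$, with $X$ lower triangular and $\tau=\tan\vartheta$, we have
\[
\begin{pmatrix}\cos\vartheta&-\sin\vartheta\\ \sin\vartheta&\cos\vartheta\end{pmatrix}
=\exp(\tau X)\begin{pmatrix}\cos\vartheta&-\sin\vartheta\\0&1/\cos\vartheta\end{pmatrix}.
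\]
By shortness and the lifting rule, the left side lifts from $u$ on the closed interval $0\le\pm\vartheta\le\pi/2$. On this lift $J$ is bounded, and it equals $(\cos\vartheta)^{-h}J(\exp(u,\tau X))$.
\end{proof}

\begin{proposition}\label{harnack}
There is a compact subset of $\G$ that meets every $Q_l$-orbit in $\cS_l$ lying over $U$, for $l=1,2$.
\end{proposition}

\begin{proof}
Let $\K$ project onto $M$. Let $u\in\cS_1$ lie over $U$, and let $up\in\K$. Changing $u$ in its $Q_1$-orbit, we may write
\[
p=\exp(cX_{-1,0}+c'X_{-2,-1})k,\qquad k\in SO(2).
\]
Suppose that $(c,c')$ is unbounded along a sequence of such frames. If $c\to\pm\infty$, the line of $p^{-1}X_{10}e$ tends to $\rr e$. If $c$ is bounded, the line of $p^{-1}X_{21}e$ does. In either case the line of $p^{-1}(X_{21}+bX_{10})e$ is close to $\rr e$ for a suitable $b$. Moving $u$ along $X_{-1,-1}$, we arrange $b=0$. As $\exp(\tau X_{21})e=e+\tau X_{21}e$, one of the $X_{21}$-rays at $u$ is then short. It stays short if $u$ is moved along $E$ or $X_{-1,-2}$, since these kill $e$ and $X_{21}e$.

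We have $W_{40}(u)=W_{31}(u)=0$. If $W_{22}(u)$ or $W_{13}(u)$ is nonzero, a move along $E$ makes $J=W_{13}$ nonzero. Otherwise $W_{04}(u)\ne0$, and a move along $X_{-1,-2}$ makes $J=X_{12}W_{04}$ nonzero. In both cases $J$ has a weight $(1,n)$, so it is killed by $X_{-2,-1}$, by Lemma~\ref{jets}. Lemma~\ref{pole} gives $J=O(\tau^{-1})$. But $X_{21}^jJ$ has positive $\deg_1$ for large $j$, so $J$ is a nonzero polynomial along the ray. This contradiction settles $l=1$.

For $u\in\cS_2$ we now know that, after a move in $Q_2$, some $u\exp(cX_{-1,-1})$ lies in a fixed compact set. If $c$ is large, an $X_{11}$-ray at $u$ is short. Along it a nonzero component of $W$ is both polynomial and $O(\tau^{-4})$, which is impossible.
\end{proof}

\section{Symmetries transverse to the multiple root}\label{s4}

Let $O_0$ be the open invariant set on which $W(\bar\xi,\bar\xi,\bar\xi,\cdot)\ne0$. The aim of this section is to prove:

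\begin{proposition}\label{caseA}
The set $O_0$ is empty.
\end{proposition}

Assume it is not. In this section degree means $\deg_2$, and $\psi=s^{12}$.

Over $O_0$ we have $\psi\ne0$ on $\cS_1$. By \eqref{van} and Lemma~\ref{inS}, the limit frames over $O_0$ lie in $\cS_2$. For them $\be_k$ is bounded above, because $W\neq0$. By \eqref{van} they also satisfy
\[
s^{-1,0}=s^{-2,-1}=s^{-1,1}=0 .
\]
Let $\cS$ be the set of all frames in $\cS_2$ over $O_0$ that satisfy these three equations. It is invariant under $Q_2$ and the flow. By Lemma~\ref{dense} and Proposition~\ref{harnack}, it meets every fibre over $O_0$.

\subsection{Frames along an orbit}

Fix $u\in\cS$. Proposition~\ref{harnack} gives elements
\[
q_t=a_t\exp(c_1E+c_2X_{0,-1}+c_3X_{-1,-2}),\qquad a_t=(\al_t,\be_t),\quad c_i=c_i(t),
\]
such that $\phi^t(uq_t)$ stays in a compact set for $t\in\rr$. The three root vectors commute. The elements $q_t^{-1}q_{t'}$ are bounded for $|t-t'|\le1$.

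Call a flow-invariant function of weight $(m,n)$ \emph{extremal} if it is constant on the orbit of $u$ under the unipotent part of $Q_2$. If it is nonzero at $u$, then $m\al_t+n\be_t$ is bounded above. The functions $\psi$ and $s^{01}$ are extremal. So is $W_{13}$, and so is $W_{04}$ if $W_{13}(u)=0$. Hence
\begin{equation}\label{cone}
\nu_t=\al_t+2\be_t\ \text{is bounded below},\qquad\be_t\ \text{is bounded above}.
\end{equation}
Among the jets that are nonzero at $u$, take those of largest degree, and among these one with the smallest $m$. This \emph{leading jet} is extremal as well.

\begin{lemma}\label{ends}
The functions $c_1,c_2,c_3$ are not all bounded.
\end{lemma}

\begin{proof}
Suppose they are. By \eqref{proper} and \eqref{cone}, $\al_t\to+\infty$ both as $t\to+\infty$ and as $t\to-\infty$. So there are $t_k,t_k'$, tending to opposite ends of $\rr$, with $\al_{t_k}-\al_{t_k'}$ bounded and $\delta_k=\be_{t'_k}-\be_{t_k}\ge0$. Put $d_k=(0,\delta_k)\in A$. We may assume that $v_k=\phi^{t_k}(ua_{t_k})$ converges to a frame $v$. The frames $\phi^{t_k'-t_k}(v_kd_k)$ stay in a compact set, so $\delta_k\to\infty$ by \eqref{proper}.

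The maps $\Ad(d_k^{-1})$ do not expand $\g_-$. Hence the frames $\exp(v_k,X)d_k$ are tame for all small $X\in\g_-$. It follows that $W_{mn}(\exp(v,X))=0$ for $n>0$. Near $\pi(v)$, therefore, a nonzero $W$ has only one root, and this root is close to the line $X_{01}$ of $v$. But at $v_k$ the quartic is nonzero and has the root $X_{10}$.
\end{proof}

\begin{lemma}\label{nu}
The function $\nu_t$ is unbounded. On $\cS$, all jets of degree $\ge0$ vanish, and so does $s^{-1,-1}$, provided that $s^{01}=0$.
\end{lemma}

\begin{proof}
If $\nu_t$ were bounded, $\psi(ua_t)$ would be bounded away from zero. The components $s^{21},s^{11},s^{01},s^\fa$ are bounded at $ua_t$. In passing to $uq_t$, the components $s^{21}$ and $s^{11}$ change by nonzero multiples of $c_1\psi$ and $c_2\psi$. The component $s^\fa$ changes by a nonzero multiple of $c_3\psi$ and a multiple of $c_2s^{01}$. So all $c_i$ would be bounded, contrary to Lemma~\ref{ends}.

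A leading jet of degree $0$ would bound $\nu_t$ above. If $s^{01}=0$, then $s^{-1,-1}$ is extremal of weight $(1,1)$, and $\al_t+\be_t=\nu_t-\be_t$ is unbounded above.
\end{proof}

Let $B$ be the Killing form of $\g$. Then $B(s,s)$ is a smooth flow-invariant function on $M$.

\begin{lemma}\label{beta}
We have $s^{01}=0$ on $\cS$. If $\be_t$ is bounded, then $B(s,s)$ vanishes at $u$.
\end{lemma}

\begin{proof}
If $s^{01}(u)\ne0$, then $\be_t$ is bounded. So for both claims we may assume that $\be_t$ is bounded. Then $\al_t$ is unbounded above, and the leading jet has $m=0$. Thus all jets of degree $>-4$ vanish at $u$, and $W_{04}(u)\ne0$. Moving $u$ along $X_{-1,-2}$, we arrange $X_{12}W_{04}(u)=0$.

In passing from $ua_t$ to $uq_t$, the jets $X_{12}W_{04}$ and $X_{01}W_{04}$ change by nonzero multiples of $c_3W_{04}$ and $c_2W_{04}$. So $c_2$ and $c_3$ are bounded. Hence $c_1$ is unbounded, and the frames $ua_t\exp(c_1E)$ are tame. Boundedness of $s^{10}$ and $s^{1,-1}$ on these frames gives $s^{01}(u)=0$ and $(\al-\be)(s^\fa(u))=0$. The equation $\xi W_{04}=0$ at $u$ gives $\be(s^\fa(u))=0$. So $s^\fa(u)=0$.

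On the same frames, $B(s,s)$ is therefore a combination of $s^{12}s^{-1,-2}$ and $s^{11}s^{-1,-1}$. Both tend to zero along a sequence with $\al_t\to\infty$.
\end{proof}

\subsection{A reduction of the Cartan bundle}

Over $O_0$ the quartic has a root of multiplicity $3$ or $4$. Let $O\subset O_0$ be the open set where the multiplicity is $3$, if this is nonempty, and let $O=O_0$ otherwise. Accordingly put $(m,n)=(1,3)$ or $(0,4)$, and $K=W_{mn}$.

Write the multiple root as $X_{10}+\ell X_{01}$. Then $\ell$ is a smooth function killed by $\p_+$, and near $\{\ell=0\}$ the function $W_{40}$ is $\ell^n$ times a unit. For each root vector $X\in\g_-$ and $j\le8$, the jet $X^jW_{40}$ has degree $\ge0$. Hence
\[
\ell=X\ell=X^2\ell=0\quad\text{on $\cS$ over $O$.}
\]
Consider the five equations
\[
\ell=0,\quad X_{01}\ell=0,\quad s^{01}=0,\quad s^{-1,1}=0,\quad\be(s^\fa)=0 .
\]
Since $\psi\neq0$, they determine in turn the fibre coordinates along $X_{-1,1}$, $X_{-1,0}$, $X_{-1,-1}$, $X_{-2,-1}$, $X_{-1,-2}$, with nonzero derivatives. The first four hold on $\cS$. So they define a smooth flow-invariant subbundle $\R\subset\cS$ over $O$, with structure group $\pm A\exp\langle E,X_{0,-1}\rangle$. On $\R$ we write $s^\fa=(\la,0)$.

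\begin{lemma}\label{red}
On $\R$ the following hold.
\begin{enumerate}
\item The forms $\om^{ij}$ with $i<0$ vanish, except that $\om^{-1,-2}=cW_{13}\,\om^{01}$ with a constant $c$.
\item The function $\la$ is locally constant, and $B(s,s)\doteq\la^2$.
\item The functions $K$ and $\psi$ are killed by $\n_2$, and $X_{12}\psi=\la$, $\psi X_{12}K=-m\la K$.
\item If $m=0$, then $\Omega$ is a multiple of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $X_{01},X_{12},X_{11},X_{10},X_{21}$ have degrees $-1,0,1,2,3$. The $Z$-component of $\kappa(X,Y)$ is a jet of degree $\deg X+\deg Y-\deg Z$, so it vanishes unless this number is negative. In particular $\Omega$ has no components of negative degree, and $\Omega^\fa$ is a constant multiple of $W_{13}\,\om^{01}\wedge\om^{12}$.

From $d\ell=0$ we get $\om^{-1,1}=0$. Its structure equation then reads
\[
\om^{01}\wedge\om^{-1,0}\doteq\om^{12}\wedge\om^{-2,-1}.
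\]
Inserting $\xi$ gives $\om^{-2,-1}=0$, so $\om^{-1,0}$ is a multiple of $\om^{01}$. This multiple is zero, because $d(X_{01}\ell)=0$ and $X_{01}^2\ell=0$. Next, $ds^{01}=0$ and \eqref{kill} give $\psi\om^{-1,-1}=0$. The structure equation of $\om^{-1,-1}$ gives $\om^{-1,-2}=b\,\om^{01}$ for some function $b$. Thus $s^{ij}=0$ for $i<0$, and $B(s,s)\doteq\la^2$. The $\fa$-component of \eqref{kill} is
\begin{equation}\label{acomp}
ds^\fa=\big(\psi b\,[X_{12},X_{-1,-2}]+s^{0,-1}[X_{0,-1},X_{01}]-\psi\,\kappa(X_{12},X_{01})^\fa\big)\,\om^{01}.
\end{equation}

Suppose $\la$ is not locally constant. By Sard's theorem, $B(s,s)$ takes a nonzero regular value at some point of $O$. The level set is compact, so $dB(s,s)$ is bounded away from zero along the orbit of this point. By \eqref{acomp}, its size at $uq_t$ is comparable to $\exp\be_t$. So $\be_t$ is bounded, contrary to Lemma~\ref{beta}. This proves (2). The two brackets in \eqref{acomp} are linearly independent, so $b$ and $s^{0,-1}/\psi$ are constant multiples of $W_{13}$. This proves (1).

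Let $m=0$. Then $\om$ has values in the subalgebra with $i\ge0$, and $\Omega^\fa=0$, $s^{0,-1}=0$. By degrees and $W_{13}=0$, the form $\Omega^{0,-1}$ is a multiple of $\om^{01}\wedge\om^{12}$. It vanishes by the $(0,-1)$-component of \eqref{kill}. This proves (4). Now use the Bianchi identity $d\Omega=[\Omega,\om]$. Its components along $X_{10}$ and $X_{21}$ give $\Omega\doteq W_{04}\,\om^{01}\wedge\om^{12}E$. Its $E$-component then gives $dW_{04}\equiv0$ modulo $\om^{01},\om^{12},\om^\fa$. So $\n_2$ kills $K$.

If $m=1$, then $\n_2$ kills $K$ by degrees. The claims on $\psi$ follow from \eqref{kill}, and the last equation in (3) is $\xi K=0$.
\end{proof}

Put $\f=\langle X_{10},X_{11},X_{21},X_{12}\rangle$ and $Y=X_{01}+cW_{13}X_{-1,-2}$. These are smooth vector fields on all of $\G$, and they are tangent to $\R$. Since $\R$ is closed over $O$, their integral curves can leave $\R$ only where $K\psi$ tends to zero.

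\begin{lemma}
We have $m\la=0$.
\end{lemma}

\begin{proof}
Suppose $m=1$ and $\la\ne0$. Along the $X_{12}$-lines in $\R$, the function $\psi$ is affine with slope $\la$, and $K\psi$ is constant. So these lines never reach $\psi=0$. For $u\in\R$ write $uq_t=u_t\exp(c_3X_{-1,-2})$ with $u_t\in\R$, and take times with $\nu_t\to\infty$. Then $\psi(u_t)\to0$.

If $c_3$ is bounded along these times, the $u_t$ are tame. Their $X_{12}$-lines then exist for a uniform time and reach $\psi=0$, a contradiction. If $c_3$ is unbounded, some $X_{12}$-ray in $\R$ is short. Along it $K$ decays like $\tau^{-1}$, whereas Lemma~\ref{pole} gives $K=O(\tau^{-3})$.
\end{proof}

We now fix a connected component of $O$. If $\la=0$ on it, we call it $O'$ and put
\[
\Theta=|K|^3|\psi|^{2n-m}.
\]

If $\la\ne0$, then $m=0$. We put $\Theta=|K|$ and enlarge the component across $\{\psi=0\}$ as follows. Let $O^+\subset U$ be the open set where the Taylor series of $W(\bar\xi,\bar\xi,\bar\xi,\cdot)$ is nonzero. The set $O$ is dense in it, so $W$ has a fourfold root there. Over $O^+$ the equations
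\[
\ell=X_{01}\ell=X_{11}K=X_{12}\ell=X_{12}K=0
\]
determine in turn the same five fibre coordinates as before, and they hold on $\R$. So they extend $\R$ to a smooth subbundle of $\cS_2$ over $O^+$, on which Lemma~\ref{red} holds by continuity. Let $O'$ be the component of $O^+$ that contains the chosen one. Over $O'$ we have $X_{12}^4\big(W(\bar\xi,\bar\xi,\bar\xi,\bar\xi)\big)\doteq\la^4K$ on $\R$, so a limit of such frames with $K\ne0$ still lies over $O^+$.

In both cases, from now on $\R$ denotes the bundle over $O'$. The function $\Theta$ is killed by $\f$, and integral curves of $\f$ and $Y$ can leave $\R$ only where $\Theta$ tends to zero.

\subsection{An invariant foliation}

\begin{proof}[Proof of Proposition~\ref{caseA}]
1. The function $K$ is a nonzero constant along the $X_{12}$-rays in $\R$. By Lemma~\ref{pole} none of them is short. Together with Proposition~\ref{harnack}, this gives a compact $\K\subset\G$ such that $\K\cap\R$ projects onto $O'$.

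Along the orbit of each point of $O\cap O'$ there are frames in $\K\cap\R$ on which $\Theta\to0$. For $\la\ne0$ this follows from Lemma~\ref{beta}. For $\la=0$ it follows from Lemma~\ref{nu}, since $\Theta$ has weight $-(n-2m)(2,1)$ and $2\al+\be=2\nu-3\be$.

2. By Lemma~\ref{red}, $d\om^{01}=-\be(\om^\fa)\wedge\om^{01}$ on $\R$, and the form
\[
\theta=|K\psi^m|^{1/(n-2m)}\om^{01}
\]
is closed. Up to sign it descends to $O'$. By step 1 it is bounded for a Riemannian metric on $M$. Its kernel is a foliation with flow-invariant leaves, each of which meets $O$.

Every leaf has infinite volume. Indeed, for $v\in\K\cap\R$ and a small ball $\mathcal B\subset\f$, the plaque $\pi\exp(v,\mathcal B)$ lies in a leaf and has volume bounded below. If two such plaques meet, the values of $\Theta$ at their centres are comparable. So by step 1 each leaf contains infinitely many disjoint plaques.

3. \emph{A smooth function $F$ on $O'$ that is constant on leaves is constant.} The ratio $|dF|/|\theta|$ is constant on leaves, since $\theta$ is closed. So $dF$ is bounded on the union of the leaves through a short transversal interval. If $F$ were not constant on that interval, the coarea formula and step 2 would give this union infinite volume.

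4. \emph{Integral curves of $Y$ do not leave $\R$.} Let $\la\ne0$, so that $Y=X_{01}$. The span of $\f$ and $E$ kills $W_{04}$, and by Lemma~\ref{red}(4) it is stable under brackets with $X_{01}$. So the function $R$ of Lemma~\ref{schwarz} descends to $O'$ and is constant on leaves. By step 3 it is constant, and Lemma~\ref{schwarz} gives the claim.

Let $\la=0$, and put $\varrho=(2\al+\be)(\om^\fa)$. On $\R$ we have
\[
d\log\Theta=F\theta-(n-2m)\varrho
\]
for some function $F$. The structure equation shows that $d\varrho$ is a multiple of $\om^{01}\wedge\om^{12}$, because $2\al+\be$ vanishes on $[X_{01},X_{0,-1}]$. Inserting $\xi$ and using $\varrho(\xi)=0$ shows that $d\varrho=0$. Hence $dF\wedge\theta=0$, and $F^2$ is constant by step 3. So $Y\log\Theta$ is bounded on the part of $\R$ in any compact subset of $\G$. This gives the claim.

5. Choose $v_k\in\K\cap\R$ with $v_k\to v$ and $\Theta(v_k)\to0$. The vectors in $\f$ and $Y$ project onto $TM$. So for large $k$ we can reach the fibre of $v$ from $v_k$ by flowing briefly along $\f$ and then along $Y$. These curves stay in $\R$. Hence $\pi(v)\in O'$ and $v\in\R$, so $\Theta(v)\ne0$. This is a contradiction.
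\end{proof}

\section{Symmetries along the multiple root}\label{s5}

We now know that $W(\bar\xi,\bar\xi,\bar\xi,\cdot)=0$ on all of $M$. We shall find a finite invariant measure and then use recurrence.

\subsection{A finite invariant measure}

Let $O=U\cap\{\bar\xi\ne0\}$. By \eqref{order} it is dense in $U$. On $O$, the line of $\bar\xi$ is a multiple root of $W$.

Limit frames over $O$ have $s^{12}=0$. Otherwise they would lie in $\cS_2$, and $X_{10}$ would be the only multiple root. By Lemma~\ref{dense} and Proposition~\ref{harnack}, over every point of $O$ there is a frame $v\in\cS_1$ with $s^{12}(v)=0$, lying in a fixed compact set.

Suppose that $\bar\xi$ has constant multiplicity $n=4-m$ on an open subset of $O$. Such subsets cover a dense part of $O$. There $W_{40}$ is $(s^{12})^n$ times a unit near $v$. On frames with $s^{12}=0$, the function
\[
\mu=W_{mn}/(s^{21})^{n-m}
\]
defines a nowhere vanishing flow-invariant density of weight $(2n-m)(1,1)$. If $m=0$, then $W_{40}\doteq\mu\,(s^{12})^4$.

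By \eqref{kill}, $X_{11}s^{12}\doteq s^{01}$ and $X_{01}s^{12}\doteq s^{11}$. The jet $X_{11}^nW_{40}$ has positive $\deg_1$, so $s^{01}(v)=0$. The jet $X_{01}^nW_{40}$ has $\deg_1$ equal to $m$, so $s^{11}(v)=0$ if $m>0$.

Let $\chi$ be the square of the length of $\xi$ for $[g]_\D$. It is a density of weight $(-2,-2)$, and a combination of $(s^{11})^2$, $s^{10}s^{12}$ and $s^{01}s^{21}$. Thus $\chi(v)\doteq s^{11}(v)^2$. We distinguish two cases.

\emph{The non-null case: $O'=O\cap\{\chi\ne0\}$ is nonempty.} Then $m=0$ on a dense part of $O'$, and hence on $O'$. Since $X_{01}^4W_{40}\doteq\mu\chi^2$ at $v$,
\begin{equation}\label{bd}
\text{the density $\mu\chi^2$, of weight $(4,4)$, is bounded on $O'$.}
\end{equation}

\emph{The null case: $\chi=0$ on $O$.} Then $s^{11}(v)=0$, so by \eqref{kill} the derivatives of $\bar\xi$ along $X_{10},X_{01}$ vanish at $v$. For any fixed connection and norms we obtain
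\begin{equation}\label{gron}
|\nabla_X\bar\xi|\le c\,|X|\,|\bar\xi|\qquad\text{for $X\in\D$, on the closure of $U$.}
\end{equation}

\begin{lemma}\label{loj}
In the null case, $|W|\le c_j|\bar\xi|^j$ on $M$ for every $j$.
\end{lemma}

\begin{proof}
Let $y\in M$. Let $r$ be the minimum of $1$ and the distance from $y$ to the set where $W$ vanishes to infinite order. The ball of radius $r$ about $y$ lies in the closure of $U$. The points reached from $y$ by curves of length less than $r$ tangent to $\D$ fill a ball whose radius is comparable to $r^3$. By \eqref{gron}, $|\bar\xi|\le c|\bar\xi(y)|$ on this smaller ball.

By \eqref{order}, there is a $k$ such that the $k$-jet of $\bar\xi$ is bounded away from zero on $M$. Taylor's formula then gives $r^{3k}\le c|\bar\xi(y)|$. If $r<1$, then $|W(y)|\le c_jr^j$ for all $j$, and the lemma follows. If $r=1$, then $\bar\xi(y)$ is bounded below.
\end{proof}

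In the null case we thus have $O=U$. Let $O'\subset O$ be the open set on which $m$ is maximal. Then $\mu$ is bounded on $O'$.

In both cases, a power of a bounded invariant density is an invariant measure on $O'$, finite and of full support. By the Poincar\'e recurrence theorem, recurrent points are dense in $O'$.

\subsection{Recurrence}

Let $\hat O$ be the set of frames over $O'$ with
\[
s^{12}=0,\qquad s^{21}=1,\qquad|\mu|=1,\qquad X\mu=0\ \text{ for all }X\in\g_- .
\]
The last condition is the choice of the Weyl structure of $\mu$. So $\hat O$ is a flow-invariant principal bundle with group $\exp(\rr E)$. If $u\in\hat O$ lies over a recurrent point, then
\begin{equation}\label{rec}
\phi^{t_k}(u)\exp(T_kE)\to u
\end{equation}
for some $t_k\to\infty$. By \eqref{proper}, $|T_k|\to\infty$.

It follows that \emph{a smooth flow-invariant function on $\hat O$ that is polynomial on the fibres is constant on the fibres}. It therefore belongs to the algebra $\I$ of smooth flow-invariant functions on $O'$. Applied to $W_{m-1,n+1}$, this shows that $m=0$. Applied to $s^{10}$, it shows that $s^{01}=0$ on $\hat O$. Put $f=s^{11}$, so that $\chi\doteq f^2$ on $\hat O$.

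For $X_{ij}\in\g_-$, let $Y_{ij}$ be the vector field on $\hat O$ with $\om(Y_{ij})\in X_{ij}+\p$ and $\om^{1,-1}(Y_{ij})=0$. Together with $E$ these fields form a parallelism. The components of $\om(Y_{ij})$, the components of $\xi$, and the structure functions of the parallelism are invariant and polynomial on the fibres. So they lie in $\I$. For the same reason $Y_{ij}\I\subset\I$. For any two of these fields, $\om([Y,Y'])\equiv[\om(Y),\om(Y')]$ modulo $\p$.

Normalize $X_{01}=[X_{-1,1},X_{10}]$, $X_{21}=[X_{11},X_{10}]$ and $X_{12}=[X_{11},X_{01}]$. Since $\mu$, $s^{21}$ and $s^{12}$ are locally constant on $\hat O$, equation \eqref{kill} gives
\[
\om^\fa(Y_{10})=(f,-f),\qquad\om^{-1,1}(Y_{01})=f .
\]
The field $Y_{10}$ descends to $O'$, where it equals $|\mu|^{1/8}\bar\xi$. From the brackets we read off
\begin{equation}\label{div}
[Y_{10},Y_{01}]\equiv cY_{11}-2fY_{01}\pmod{Y_{10},E},\qquad\operatorname{div}Y_{10}=2f .
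\end{equation}
Here $c\ne0$, and the divergence is taken for the volume defined by $\mu$.

Let $F\in\I$. The field $E$ kills $Y_{01}F$ and $Y_{12}F$, so $Y_{10}F=Y_{21}F=0$. Then \eqref{div} gives $cY_{11}F=2fY_{01}F$, and $\xi F=0$ gives $fY_{11}F=0$. Therefore
\begin{equation}\label{inv}
Y_{10}F=Y_{11}F=Y_{21}F=0,\qquad f\,Y_{01}F=0 .
\end{equation}

\subsection{The non-null case}

\begin{proposition}\label{B1}
The non-null case does not occur.
\end{proposition}

\begin{proof}
Here $f\ne0$. By \eqref{inv}, every $F\in\I$ is constant along $\D$, and hence locally constant. This applies to $F=\mu\chi^4$.

Extended by zero outside $U$, this $F$ is smooth on $\{\chi\ne0,\ \bar\xi\ne0\}$. It is locally constant where it is nonzero, so it is locally constant on this set. At a point with $\bar\xi=0$ and $\chi\ne0$ we have $s^{11}\ne0$, so $\bar\xi$ vanishes transversally there, in codimension two. Thus $F$ is a nonzero constant on some component of $\{\chi\ne0\}$, away from the zeros of $\bar\xi$. By \eqref{bd}, $\chi$ is bounded away from zero on this component. So the component is all of $M$.

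Hence $\mu$ extends to a nowhere vanishing smooth density on $M$, the set $O'$ is connected and dense, and $f$ is a nonzero constant. By \eqref{div}, the smooth vector field $|\mu|^{1/8}\bar\xi$ has constant nonzero divergence on the closed manifold $M$. This is impossible.
\end{proof}

\subsection{The null case}

Here $f=0$ and $O'=U$. By \eqref{inv}, the algebra $\I$ is killed by $E,Y_{10},Y_{11},Y_{21}$, and therefore also by $[Y_{01},Y_{11}]$. So there are two possibilities:
\begin{itemize}
\item[(i)] near some recurrent point, all elements of $\I$ are functions of a single $F\in\I$ with $Y_{01}F\ne0$;
\item[(ii)] all elements of $\I$ are locally constant.
\end{itemize}
We use Cartan's theorem on parallelisms of constant rank \cite[Chapter 14]{Olv}. Near a frame over such a point, the vector fields that commute with the parallelism and kill $\I$ form a Lie algebra $\h$. It acts locally simply transitively on the level sets of $\I$. It has dimension $5$ in case (i) and $6$ in case (ii), and $\xi$ is a central element.

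Let $c(x)$ be an integral curve of $Y_{01}$ through this frame. Let $\eta(x)\in\h$ be the element with value $E$ at $c(x)$.

\begin{lemma}\label{heis}
The elements $\eta,\eta',\eta'',\eta''',\xi$ are a basis of a Heisenberg algebra $\n\subset\h$ with centre $\rr\xi$, which does not depend on $x$.
\end{lemma}

\begin{proof}
The value of $\eta^{(j)}$ at $c(x)$ is $(\ad Y_{01})^jE$. By \eqref{div}, the projections of $\eta',\eta''$ to $\g/\p$ span $\langle X_{10},X_{11}\rangle$. The projection of $\eta'''$ has a nonzero $X_{12}$-component, and that of $\xi$ lies in $X_{21}+\rr X_{10}$. So the five elements are independent. Let $\n$ be their span.

On $M$ the field $\eta(x)$ vanishes at $\pi(c(x))$, with linear part $\pm\ad E$. Hence $[\eta,\eta']=b\eta$ and $[\eta,\eta'']\in\rr\eta$. Differentiating the first equation gives $[\eta,\eta'']=b'\eta+b\eta'$. So both brackets vanish. Likewise
\[
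\zeta:=[\eta,\eta''']=b_0\xi+b_1\eta+b_2\eta',\qquad b_0\ne0 .
\]

We claim that $\eta''''\in\n$. In case (i), $\n=\h$. In case (ii), $\h=\n\oplus\rr X$, where $X$ has value $Y_{01}$ along $c$, and $[X,\eta]=\pm\eta'$. Then $(\ad\eta)^2=0$ on $\h$. By the Jacobson--Morozov theorem, $\eta(x)$ lies in the radical, and hence in the nilradical. If $\eta''''\notin\n$, then $\h$ is nilpotent and is spanned by $\eta$, $\xi$ and $[\h,\h]$. It would then be generated by two commuting elements, which is absurd. So $\n$ does not depend on $x$.

Differentiating $[\eta,\eta'']=0$ gives $\zeta=-[\eta',\eta'']$. Differentiating both expressions for $\zeta$ and adding gives $2\zeta'=[\eta,\eta'''']\in\rr\zeta$. So the line $\rr\zeta$ is constant. Comparing coefficients in the derivative of $\zeta$ gives $b_2=b_1=0$. Thus $[\eta(x),\n]=\rr\xi$ for all $x$, and so $[\n,\n]=\rr\xi$. The brackets just found show that the induced form on $\n/\rr\xi$ is nondegenerate.
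\end{proof}

Let $N$ be the simply connected group of $\n$, and let $\varpi$ be the symplectic form on $N/\exp(\rr\xi)\cong\rr^4$.

\begin{proposition}\label{B2}
The null case does not occur.
\end{proposition}

\begin{proof}
\emph{Case} (i). Let $\mathcal B$ be a small ball in $\langle\eta',\eta'',\eta'''\rangle(0)$. For small $x$ put
\[
N_x=\exp(\rr\xi)\exp(\mathcal B)\exp(\rr\eta(x))\subset N .
\]
This is the preimage of a convex neighbourhood of $0$ in $N/\exp\langle\xi,\eta(x)\rangle\cong\rr^3$. On the union of the sets $N_x\times\{x\}$, define a local diffeomorphism into $\hat O$ by
\[
\Psi\big(\exp(t\xi)\,h\exp(\tau\eta(x)),x\big)=\phi^t(h\cdot c(x))\exp(\tau E),\qquad h\in\exp\mathcal B .
\]
It pulls the parallelism back to a left-invariant one. This holds for small $t$ and $\tau$ by the definition of $\h$. It persists along $\xi$ and $E$, because the structure functions depend only on $x$. Consequently, for $g\in N$, an identity $\Psi(gh,x)=\Psi(h,x)$ that holds at one point holds on the connected component of that point in its domain.

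The flow preserves $F$. So if $\Psi(h,x)$ is close to $c(0)$ and lies over a recurrent point, then \eqref{rec} gives such identities near $(h,x)$, for elements $g_k$ with
\[
\log g_k\equiv T_k\eta(x)+o(1)\pmod\xi .
\]
Fix one of these elements for the point $(1,0)$ with $k$ large, and call it $g$. It is not central. Its identity holds on a neighbourhood of $(1,0)$.

Now take any recurrent $(h,x)$ close enough to $(1,0)$, with its own sequence $g_k$. The elements $g$ and $g_k$ act on $\rr^3$ by small translations. By convexity, their identities hold throughout their domains in $N_x$. Hence $\Psi(gg_kh,x)=\Psi(h,x)=\Psi(g_kgh,x)$. So the flow at time $\varpi(g,g_k)$ fixes a frame, and $\varpi(g,g_k)=0$ by \eqref{proper}.

Dividing by $T_k$ gives $\varpi(g,\eta(x))=0$ for a dense set of small $x$. These $\eta(x)$ span $\n/\rr\xi$, so $g$ is central. This is a contradiction.

\emph{Case} (ii). We first show that $U=M$. Otherwise some curve tangent to $\D$ starts in $U$ and first leaves it at a point $z$. By \eqref{gron}, $\bar\xi(z)\ne0$. Near $z$, choose two vector fields that span $\D$, are transverse to $\bar\xi$, and whose integral curves are projections of curves $\exp(u,\tau X_{01})$.

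The frames in $\hat O$ realize as $X_{01}$ every line of $\D$ other than that of $\bar\xi$. The restriction to $\hat O$ of the function $R$ of Lemma~\ref{schwarz} lies in $\I$, so it is locally constant. By that lemma, the local flows of the two fields preserve $U$. Chow's theorem gives $z\in U$, a contradiction.

So $\hat O$ is an $\rr$-bundle over the compact manifold $M$. The fields of the parallelism span a Lie algebra isomorphic to $\h$, in which $(\ad E)^2=0$. They therefore grow at most linearly along the fibres, and they are complete. By \cite{Pal},
\[
\hat O=\Lambda\backslash(\rr\ltimes N)
\]
for a discrete subgroup $\Lambda$, and the flow is multiplication by $\exp(t\xi)$. The projection of $\Lambda$ to $\rr$ is dense, since otherwise a periodic function on $\rr$ would give a nonconstant element of $\I$.

By \eqref{proper}, $\Lambda$ meets $\exp(\rr\xi)$ trivially. So $\Lambda\cap N$ is abelian, and its image in $\rr^4$ spans an isotropic subspace $\mathfrak l$, of dimension at most $2$.

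Let $\Lambda h$ lie over a recurrent point, and put $w=\Ad(h)E$. By \eqref{rec}, $\Lambda$ contains elements that equal $\epsilon_k\exp(-T_kw)$ modulo $\exp(\rr\xi)$, with $\epsilon_k\to1$. Their commutators with a fixed $g\in\Lambda$ lie in $\Lambda\cap N$. The images of these commutators in $\rr^4$ are $\pm T_k\big((\Ad g-1)w+o(1)\big)$. So $(\Ad g-1)w\in\mathfrak l$.

These vectors $w$ span $\rr^4$, and the projection of $\Lambda$ to $\rr$ is dense. Hence the generator of $\rr$ acts on $\rr^4$ with rank at most $2$. But its image contains the independent vectors $\eta',\eta'',\eta'''$. This is a contradiction.
\end{proof}

\section{Compactness of the symmetry group}

We can now prove the results stated in the introduction.

\begin{thma}
If $M$ is closed and connected and $\Aut_0(\D)$ is not compact, then $\D$ is flat.
\end{thma}

\begin{proof}
A noncompact connected Lie group has a one-parameter subgroup that is not relatively compact. This flow lifts to the orientation cover, where it is still not relatively compact. So we may assume that $M$ is oriented. If $\D$ were not flat, the standing assumptions of Sections~\ref{s3}--\ref{s5} would hold. Propositions~\ref{caseA}, \ref{B1} and~\ref{B2} show that this is impossible.
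\end{proof}

\begin{proof}[Proof of Theorem B]
1. By Theorem~A, $\Aut_0(\D)$ is compact. Averaging a metric in $[g]_\D$ over this group gives an invariant one. If $\mathbf{aEs}([g]_\D)=0$, then \eqref{HS} shows that $\Aut_0(\D)$ is the identity component of the conformal group. Almost Einstein scales correspond to parallel standard tractors, and $G_2$ fixes no nonzero vector of $\rr^7$. So there are none if the holonomy is $G_2$.

2. By Theorem~A, $\D$ is flat. The developing map $M\to G_2/P$ is a local isomorphism from a compact manifold, and hence a covering. Since $G_2/P\cong S^2\times S^3$ is simply connected, it is an isomorphism.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ald} Aldape T., Failure of Lichnerowicz-type result in parabolic geometries of real rank at least 3, arXiv:2509.12542.

\bibitem{Alt} Alt J., Essential parabolic structures and their infinitesimal automorphisms, \emph{SIGMA} \textbf{7} (2011), 039.

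\bibitem{BCR} Bochnak J., Coste M., Roy M.-F., Real algebraic geometry, Springer, 1998.

\bibitem{Cap} \v{C}ap A., Infinitesimal automorphisms and deformations of parabolic geometries, \emph{J. Eur. Math. Soc.} \textbf{10} (2008), 415--437.

\bibitem{CM} \v{C}ap A., Melnick K., Essential Killing fields of parabolic geometries, \emph{Indiana Univ. Math. J.} \textbf{62} (2013), arXiv:1208.5510.

\bibitem{CS} \v{C}ap A., Slov\'ak J., Parabolic geometries I, Amer. Math. Soc., 2009.

\bibitem{Cartan} Cartan \'E., Les syst\`emes de Pfaff \`a cinq variables et les \'equations aux d\'eriv\'ees partielles du second ordre, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{27} (1910), 109--192.

\bibitem{DG} D'Ambra G., Gromov M., Lectures on transformation groups: geometry and dynamics, \emph{Surveys in Differential Geometry} \textbf{1} (1991), 19--111.

\bibitem{Eri} Erickson J.W., Higher rank parabolic geometries with essential automorphisms and nonvanishing curvature, arXiv:2202.08881.

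\bibitem{Fr07} Frances C., Sur le groupe d'automorphismes des g\'eom\'etries paraboliques de rang 1, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{40} (2007), 741--764.

\bibitem{Fr08} Frances C., Essential conformal structures in Riemannian and Lorentzian geometry, in Recent Developments in Pseudo-Riemannian Geometry, Eur. Math. Soc., 2008.

\bibitem{Fr12} Frances C., D\'eg\'en\'erescence locale des transformations conformes pseudo-riemanniennes, \emph{Ann. Inst. Fourier} \textbf{62} (2012), 1627--1669.

\bibitem{Fr15} Frances C., About pseudo-Riemannian Lichnerowicz conjecture, \emph{Transform. Groups} \textbf{20} (2015), 1015--1022.

\bibitem{FM19} Frances C., Melnick K., Topology of automorphism groups of parabolic geometries, \emph{Geom. Topol.} \textbf{23} (2019), arXiv:1703.10922.

\bibitem{FM23} Frances C., Melnick K., The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds, arXiv:2108.07215.

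\bibitem{HS} Hammerl M., Sagerschnig K., Conformal structures associated to generic rank 2 distributions on 5-manifolds -- characterization and Killing-field decomposition, \emph{SIGMA} \textbf{5} (2009), 081.

\bibitem{Fer} Lelong-Ferrand J., Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, \emph{Acad. Roy. Belg. Cl. Sci. M\'em.} \textbf{39} (1971).

\bibitem{Meh} Mehidi L., Conformal quotients of plane waves, and Lichnerowicz conjecture in a locally homogeneous setting, arXiv:2503.08614.

\bibitem{MP} Melnick K., Pecastaing V., The conformal group of a compact simply connected Lorentzian manifold, \emph{J. Amer. Math. Soc.} \textbf{35} (2022), arXiv:1911.06251.

\bibitem{Nur} Nurowski P., Differential equations and conformal structures, \emph{J. Geom. Phys.} \textbf{55} (2005), 19--49.

\bibitem{Oba} Obata M., The conjectures on conformal transformations of Riemannian manifolds, \emph{J. Differential Geom.} \textbf{6} (1971), 247--258.

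\bibitem{Olv} Olver P.J., Equivalence, invariants, and symmetry, Cambridge University Press, 1995.

\bibitem{Pal} Palais R.S., A global formulation of the Lie theory of transformation groups, \emph{Mem. Amer. Math. Soc.} \textbf{22} (1957).

\bibitem{Pec} Pecastaing V., Lorentzian manifolds with a conformal action of $SL(2,\rr)$, arXiv:1609.00358.

\bibitem{YC} Yomdin Y., Comte G., Tame geometry with application in smooth analysis, \emph{Lecture Notes in Math.} \textbf{1834}, Springer, 2004.

\end{thebibliography}

\end{document}
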